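\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\title{Closed $G_2$-structures with a single conical singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed connected spin 7-manifold carries, in every cohomology class, a closed $G_2$-structure with a single conical singularity, modelled on one universal cone over $S^6$. In particular $S^7$ carries a smooth exact 3-form which is positive away from one point. The proof uses an iterated collapse of positive sections along a coassociative submanifold.
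\end{abstract}

\section{Introduction}

This paper is about the existence problem for closed $G_2$-structures: which compact 7-manifolds carry a closed positive 3-form, and in which cohomology classes \cite{Bryant}? The best known open case is $S^7$ (see the recent survey \cite{FinoFowdar}). On open manifolds Gromov's $h$-principle applies, so the whole difficulty is to extend a given structure over a ball. This is a case of the boundary value problem posed by Donaldson \cite[section 3]{DonaldsonBoundary}. We solve the extension problem for all boundary data, at the price of one conical point.

A \textbf{closed $G_2$-cone} over $S^6$ is a positive 3-form $d(R^3\omega)$ on $\R^7\setminus 0$, where $R$ is the radius and $\omega$ is a 2-form on $S^6$.

\begin{thm}\label{ball}
There is a closed $G_2$-cone $\phi_C$ over $S^6$ with the following property. Given any closed $G_2$-structure near the boundary of the ball $B^7$, there is a closed $G_2$-structure on $B^7\setminus 0$ which agrees with it near $\partial B^7$, and is isomorphic near $0$ to the tip of $\phi_C$.
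\end{thm}

\begin{thm}\label{closed}
Let $M$ be a closed connected spin 7-manifold, and $o\in M$. Every class in $H^3(M,\R)$ contains a smooth 3-form which vanishes at $o$, is positive on $M\setminus o$, and is isomorphic to the tip of $\phi_C$ on a punctured neighbourhood of $o$.
\end{thm}

Thus the metric completion of $M\setminus o$ is homeomorphic to $M$. There is no hypothesis on $\pi_1$, $p_1$ or $b_3$, and the class may be zero. We stress that the singular point is not removed, so \emph{the existence of a smooth closed $G_2$-structure on $S^7$ is not settled here}. What follows is that the general problem reduces to one explicit model: if the tip of $\phi_C$ can be replaced by a smooth ball, then every closed spin 7-manifold has closed $G_2$-structures in every class. We also obtain a statement about smooth $G_2$-cobordisms (Corollary \ref{directed}).

The result relates to earlier work as follows.
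\begin{itemize}
\item Gromov's theorem \cite{Gromov}\cite{EM} gives closed $G_2$-structures on $M\setminus o$, with no control near $o$. On closed manifolds, $h$-principles hold for coclosed $G_2$-structures \cite{CN} and for some other stable forms \cite{Mayther}. The closed $G_2$ relation is not ample, and those methods do not apply to it.

\item For the zero class there are obstructions to symmetric solutions on compact manifolds \cite{PR}\cite{FMR}. Our structures use symmetry only locally.

\item The statement is modelled on the theorem of Eliashberg and Murphy \cite{EMurphy} on symplectic forms with one conical singularity, where a cohomological condition is needed. The plan of joining all holes to one prepared model is borrowed from Borman, Eliashberg and Murphy \cite{BEM}. We use no results from contact topology.

\item The geometry resembles that of Li's iterated collapsing \cite{Li}, which builds on Donaldson \cite{Donaldson} and Baraglia \cite{Baraglia}. There a $G_2$-structure on a circle bundle over a fibration by 4-manifolds over a surface is encoded in a positive section, the collapsing rates are tuned against each other, and the manifold closes up along the boundary of the surface. Our cone has this shape, with $S^2\times S^2$ in place of K3. Since we ask only for closedness, we have an inequality where Li has the weighted maximal submanifold equation.
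\end{itemize}

The guiding idea is that in a collapsed coassociative fibration, the positive section and the volume form of the base can be prescribed almost independently. We first arrange that positivity fails only through a deficit of base volume. The neighbourhood of the cone point can pay for a very small deficit. We then stretch this neighbourhood along one long coassociative strip, which runs through the bad region many times, and three nested collapsing scales allow it to pay on every passage.

\section{Local differential geometry}

\subsection{Positive sections and collapsing}

On $\R^3_y\oplus\R^4_x$ put $\omega_i=dx_0dx_i+dx_jdx_k$ for cyclic $(ijk)$, and $\vol=dy_1dy_2dy_3$. A 3-form is \textbf{positive} if it lies in the $GL(7,\R)$-orbit of
\[
\vol-\sum dy_i\wedge\omega_i=\vol-d(y\cdot\omega).
\]
A \textbf{positive triple} is an element of the $GL^+(3)\times GL(4)$-orbit of $(\omega_i)$. We recall from \cite[section 2]{DonaldsonBoundary} that $dv\wedge\omega+\rho$ on $\R_v\oplus\R^6$ is positive if and only if $\rho$ is \textbf{definite} (the real part of a complex volume form) and $\omega$ tames one of the two complex structures $\pm J_\rho$. For fixed $J_\rho$ this is a convex condition on $\omega$.

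We decompose 3-forms into types $(p,q)$, where $p$ counts the $dy_i$. We call $\phi$ \textbf{fibred} if $\phi^{0,3}=0$ and $\phi^{1,2}=-\sum dy_i\wedge\omega_i'$ for a positive triple $\omega'$.

\begin{lem}\label{collapse}
(i) A positive form vanishing on $\R^4$ is fibred, possibly after replacing $y$ by $-y$. If $\phi$ is positive and fibred, then $\phi+\lambda\vol$ is positive for all $\lambda\geq0$.

(ii) Let $\mathcal K$ be a compact set of fibred forms, and $\mathcal K'\subset\mathcal K$ a compact set of positive forms. There are $\lambda_0,c>0$ such that $\phi+\lambda\vol+e$ is positive whenever
\[
|e^{p,q}|\leq c(1+\lambda)^{(p-1)/2}\quad\text{for all }p+q=3,
\]
and either $\phi\in\mathcal K$, $\lambda\geq\lambda_0$, or $\phi\in\mathcal K'$, $\lambda\geq0$.
\end{lem}

\begin{proof}
Neither $\vol$ nor the triple depends on the choice of complement to $\R^4$. As $G_2$ is transitive on coassociative planes, using the orthogonal complement we get $\phi=\lambda'\vol-\sum dy_i\wedge\omega'_i$, with $\lambda'>0$ and $\omega'$ positive for one orientation of $\R^3$. This gives (i).

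For (ii), rescale $y$ by $(1+\lambda)^{-1/3}$ and $x$ by $(1+\lambda)^{1/6}$. This multiplies type $(p,q)$ by $(1+\lambda)^{(1-p)/2}$. The rescaled $\phi+\lambda\vol$ tends uniformly to $\vol+\phi^{1,2}$ as $\lambda\to\infty$. So in both cases it stays in a compact set of positive forms.
\end{proof}

\subsection{An iterated fibration over a surface}\label{ansatz}

Identify $\mathfrak{su}(2)$ with $(\R^3,\times)$ and let $\theta=-g^{-1}dg$ on $S^3$, so that $d\theta_i=\theta_j\wedge\theta_k$. On $S^3\times S^2\ni(g,n)$ let $\sigma$ be the area form of $S^2$, and put
\[
\eta=n\cdot\theta,\quad \varpi=n\cdot d\theta,\quad \gamma=\sum dn_i\wedge\theta_i,\quad \gamma'=\sum\varepsilon_{ijk}n_i\,dn_j\wedge\theta_k .
\]
Then $d\eta=\gamma+\varpi$ and $d\varpi=\eta\wedge\gamma'$. The form $\eta$ is a connection on a circle bundle over $S^2\times S^2$. The only nonzero products among the four 2-forms are $\gamma^2=\gamma'^2=-2\sigma\wedge\varpi$.

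Given functions $k,a$ on a domain in the half plane $\{(u,t):u>0\}$, consider the \textbf{ansatz}
\begin{equation}\label{phi}
\begin{split}
\phi&=d(k\sigma-u\varpi-a\,dt\wedge\eta)\\
&=-a_u\,du\wedge dt\wedge\eta+du\wedge(k_u\sigma-\varpi)+dt\wedge(k_t\sigma+a\varpi+a\gamma)-u\,\eta\wedge\gamma'.
\end{split}
\end{equation}
For a constant $\Lambda>0$, the forms $\omega_i=d(e^{\Lambda t}\theta_i)$ are the standard triple on $\R^4\setminus0$. Put $z=ue^{-\Lambda t}n$ and $r=|z|$. The \textbf{flat data} $a=\Lambda u$, $k=r^3/3$ give $\phi=\vol-d(z\cdot\omega)$, where now $\vol=dz_1dz_2dz_3$.

The three 2-forms in (\ref{phi}) span a definite subspace for the wedge product exactly when $(k_t+ak_u)^2<4a^2k_u$. If also $a,a_u>0$, then $\phi$ lies in an open orbit. These inequalities define a connected set of values $(u,a,a_u,k_u,k_t)$ containing those of the flat data, so $\phi$ is positive. In particular $\phi$ is positive if
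\begin{equation}\label{ineq}
a>0,\qquad a_u>0,\qquad 0<k_u\leq1,\qquad k_t^2<a^2k_u .
\end{equation}

We use two ways to close up along $u=0$.
\begin{itemize}
\item[(X)] Suppose $a=u\,m(t)$ and $k=u^3f(u^2,t)$ with $m,f$ smooth and positive. Collapse $S^2$, using $Y=un\in\R^3$ as a coordinate. The primitive in (\ref{phi}) is smooth, and at $Y=0$ we have the positive form
\[
\phi=3f\,dY_1dY_2dY_3-\sum dY_i\wedge(m\,dt\wedge\theta_i+d\theta_i).
\]

\item[(L)] Suppose $k=u-\kappa(t)$ and $a=|\kappa'|+u\,m(u,t)$, with $\kappa'<0$ and $m$ smooth and positive. Let hats denote pullback by the involution $(g,n)\mapsto(g^{-1},\Ad_gn)$. Since $\hat\theta=-\Ad_g\theta$ and $d\hat n=\Ad_g(dn-\theta\times n)$, we have $\hat\eta=-\eta$, $\hat\varpi=\varpi$ and $\hat\sigma=\sigma+d\eta$. Hence
\[
\phi=d\Big(k\hat\sigma+\sum e_i\wedge u\hat\theta_i\Big),\qquad e_i=d\hat n_i+m\hat n_i\,dt .
\]
Collapse the spheres $\hat n=\text{const}$, with $\sqrt u$ as radius on $\R^4$. The forms $u\hat\theta_i$ are smooth, and at $u=0$ we have the positive form
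\[
\phi=|\kappa'|m^{-1}e_1e_2e_3-\sum e_i\wedge d(u\hat\theta_i).
\]
\end{itemize}

We take the closed half plane minus the origin, and use (X) for $t>0$ and (L) for $t<0$. Over a half circle we obtain $S^3\times B^3\cup B^4\times S^2$. This is the standard $S^6$, because the gluing involution extends over $S^3\times B^3$. So the total space is $\R^7\setminus0$, with the dilations $(u,t)\mapsto(\nu^2u,\nu t)$ acting radially. If $k,a$ are homogeneous of weights $2,1$ and $\phi$ is positive, then $\phi$ is a closed $G_2$-cone.

\subsection{The cone and its neighbourhood}

Fix smooth functions $\chi_0(t),\chi_1(t)$ with values in $[0,1]$. We take $\chi_0$ supported in $(-\frac34,-\frac14)$ and equal to $1$ near $-\frac12$. We take $\chi_1$ equal to $0$ near $-1$, and to $1$ for $t\geq-\frac34$.

\begin{prop}\label{tip}
There are a closed $G_2$-cone $\phi_C$, constants $\Lambda,r_0>0$, and a closed ball $P\subset\R^7$ around $0$, carrying for each small $\delta>0$ a closed $G_2$-structure $\phi_\delta$ on $P\setminus0$, such that:
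\begin{itemize}
\item[(a)] $\phi_\delta$ is independent of $\delta$ near $\partial P$.
\item[(b)] $P$ contains the region $\{-1<t<3,\ r<r_0\}$. In this region, $\phi_\delta=\vol-d(z\cdot\omega)$ wherever $r>\delta$ or $t>1$.
\item[(c)] Let $s,b>0$ depend on $\delta$, with $s/\delta\to0$ and $b^2/(s\delta)\to0$. For small $\delta$ the \textbf{core} $\{-1<t<\frac32,\ r<2\delta\}\setminus0$ carries another closed $G_2$-structure. It equals $\phi_\delta$ near $t=-1$, is isomorphic to $\phi_C$ near $0$, and wherever $r>\delta$ or $t>1$ it equals
\begin{equation}\label{core}
\vol-d(z\cdot\omega)+d\big((s\chi_1^2\,r^3/\delta^3-b\chi_0)\,\sigma\big).
\end{equation}
\end{itemize}
\end{prop}

\begin{rmk}
We shall take $b\gg s$. The term $-b\chi_0\sigma$ then makes the spheres $\{x\}\times\{r=2\delta\}$ with $t=-\frac12$ behave as if they enclosed negative volume. This is the source which pays for the deficit.
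\end{rmk}

\begin{proof}
\emph{Step 1: a degenerate solution.} Fix a smooth convex function $G(q)$, equal to $1-q$ for $q\leq\frac12$ and to $0$ for $q\geq2$, with slope $-\frac12$ on $[0.7,0.8]$. Convexity gives $G+q|G'|\leq\min(1,2|G'|)$. For a function $\kappa(t)>0$ with $\kappa'<0$, set $q=u/\kappa$ and $k^0=-\kappa G(q)$. Then $k^0_u=|G'|$ and $k^0_t=|\kappa'|(G+q|G'|)$. Suppose
\begin{equation}\label{a}
a(0,t)=|\kappa'|,\qquad a_u>0,\qquad a(\kappa/2,t)\geq\tfrac32|\kappa'| .
\end{equation}
Then $(k^0,a)$ is of type (L), satisfies (\ref{ineq}) for $0<q\leq0.8$, and
\begin{equation}\label{margin}
(k_t^0)^2\leq\tfrac89a^2k_u^0\qquad\text{for }q\geq\tfrac12 .
\end{equation}
Let $\xi(q)$ be a cutoff, equal to $0$ for $q\leq0.7$ and to $1$ for $q\geq0.8$.

\emph{Step 2: the region $t\geq-1$.} For $t<0$ take $\kappa=t^2$. For $t\geq0$ put $k^0=0$ and $\xi=1$. These functions are homogeneous, and smooth away from the origin.

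The function $\sqrt{t^2+6u}-t$ has positive $u$-derivative and satisfies (\ref{a}). Alter it homogeneously near the positive $t$-axis, keeping the $u$-derivative positive, to make it linear in $u$ there. Call the result $a^0$. Let $\zeta$ be a cutoff, nondecreasing in $u$ and independent of $u$ near $u=0$, which is $0$ on $\{u\leq3,t\leq\frac12\}$ and $1$ on $\{u\geq4\}\cup\{t\geq1\}$. Put
\[
a=(1-\zeta)a^0+\zeta\Lambda u,\qquad \ell=(1-\zeta)\frac{c_0u^3}{t^4+u^2}+\zeta\frac{r^3}3 .
\]
For $\Lambda$ large and then $c_0$ small, we have $a_u>0$, and $\ell_u>0$ for $u>0$. Choose $R_0$ such that $\zeta=1$ for $r\geq R_0$, and work in $\{r\leq2R_0,\ t\leq\frac32\}$. On $\supp\xi$ we have
\begin{equation}\label{ell}
\ell_u\leq C,\qquad \ell_t^2\leq Ca^2\ell_u .
\end{equation}
Indeed, by homogeneity and compactness we need only check this near a point of the positive $t$-axis, where $a\sim u$, $\ell_u\sim u^2$ and $\ell_t=O(u^3)$.

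Now consider
\[
k=k^0+\xi\,(\epsilon\ell-\beta\chi_0),\qquad \epsilon=\epsilon_1+\epsilon_2\chi_1^2 ,
\]
where $\epsilon_1>0$ and $\epsilon_2,\beta\geq0$ are small, and $\beta^2$ is at most a small multiple of $\epsilon_2$. We claim (\ref{ineq}) holds. For $0.7\leq q\leq0.8$ this follows from openness and homogeneity. Where $\xi=1$, put $Q=\partial_t(\epsilon\ell-\beta\chi_0)$. By (\ref{margin}),
\[
k_t^2\leq\tfrac98(k_t^0)^2+9Q^2\leq a^2k_u^0+9Q^2 .
\]
So it suffices that $9Q^2<a^2\partial_u(\epsilon\ell)$ and $\partial_u(\epsilon\ell)\leq\frac12$. This follows from (\ref{ell}) and $\epsilon_t^2\leq C\epsilon_2\epsilon$, together with two facts: $a^2\ell_u$ is bounded below where $\xi=1$ and $t\leq-\frac14$, and $\epsilon\geq\epsilon_2$ on $\supp\chi_0$. The data are of type (X) for $t>0$.

Near the origin $\epsilon$ is constant and $\phi$ is a cone. Fix one admissible constant $\epsilon_0$, small enough for the above inequalities to hold with room to spare, and call its cone $\phi_C$. With $N=t^4+u^2$, the argument for (\ref{ell}) also gives $|\ell N_u/N|\leq C\ell_u$ and $(\ell N_t/N)^2\leq Ca^2\ell_u$ near the origin. So (\ref{ineq}) survives if near the origin we let $\epsilon$ be a slowly varying function of $\log N$, which rises to the constant $\epsilon_0$ for very small $N$. We do so.

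\emph{Step 3: scaling.} The substitution $(k,a)\mapsto\mu(k,a)(u/\mu,t)$ multiplies $\phi$ by $\mu$, up to diffeomorphism. Take $\mu=\delta/R_0$ and $\epsilon_1=\mu^2$. With $\epsilon_2=\beta=0$ the data are flat for $r\geq\delta$ and for $t\geq1$. Extending by the flat data defines $\phi_\delta$ for $t\geq-1$. With $\epsilon_2=3s\mu^2/\delta^3$ and $\beta=b/\mu$ we obtain (c).

\emph{Step 4: the region $-3\leq t\leq-1$.} Fix a small $U>0$, and then $\mu_0\ll U$. Extend $\kappa=\mu t^2$ to a decreasing function which equals $\mu_0t^2$ near $t=-3$, with $\kappa,|\kappa'|\leq C\mu_0$. Extend $a$ subject to (\ref{a}), with $a\geq cu$ for a fixed $c>0$, with $a=\Lambda u$ for $u\geq U$, and independently of $\mu$ near $t=-3$. These conditions are convex and can be met locally in $t$, so a partition of unity does this. Put $k=k^0+\xi r^3/3$.

For $u\leq2U$ the added term changes $k_u$ and $k_t/a$ by $O(U^2)$. Where $\xi=1$, the square of its $t$-derivative is $O(u^6)$, while $a^2\partial_ur^3\geq c'u^4$. So (\ref{ineq}) holds as in Step 2. Take $P=\{u\leq2U,\ |t|\leq3\}$, with corners rounded.
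\end{proof}

\section{Reduction to a deficit of base volume}

A \textbf{hole} for a closed 3-form $\phi$ is an embedded product $D\times Y$, of a closed ball $D\subset\R^4_x$ and a closed rectangular box $Y\subset\R^3_y$, on which
\[
\phi=\Psi-d(y\cdot\omega).
\]
Here $\omega$ is a constant positive triple, and $\Psi$ has only types $(3,0)$ and $(2,1)$.

\begin{prop}\label{holes}
Suppose given closed $G_2$-structures near the two ends of $W=S^6\times[0,1]$, inducing the same orientation of $W$. They extend to a closed 3-form on $W$ which is positive outside the interiors of finitely many disjoint holes.
\end{prop}

We use the $h$-principle for closed $SL(3,\C)$-structures (\cite[section 4]{DonaldsonBoundary}, after \cite{CN}; see also \cite{Mayther}): on a closed oriented 6-manifold, cohomologous closed definite 3-forms which are homotopic through definite forms are homotopic through closed definite forms. The rest is a layering argument of the kind familiar from convex integration.

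\begin{proof}
Let $v$ be the coordinate on $[0,1]$. The space of definite forms on $\R^6$ is homotopy equivalent to $\R P^7$, so any two definite forms on $S^6$ are homotopic. By the $h$-principle and $H^3(S^6)=0$, we can extend the data to a closed form $\phi=\rho+dv\wedge\omega$, with $\rho$ definite on each slice. Near the ends, $\omega$ tames $J=J_\rho$. Call a 2-form on a slice \emph{elementary} if it is a semipositive $(1,1)$-form of real rank $2$.

For given $m$, fix 1-periodic functions $k_1,\ldots,k_m\geq0$ of mean $1$, supported modulo $1$ in disjoint closed intervals. Let $K_j$ be periodic with $K_j'=1-k_j$.

\emph{First layering.} Choose finitely many locally defined elementary forms $\pi_j$, and functions $f_j\geq0$ compactly supported in their domains in $\operatorname{int}W$, such that $\hat\omega=\omega+\sum f_j\pi_j$ tames $J$ everywhere. Replace $\phi$ by
\[
\phi+d\sum\varepsilon K_j(v/\varepsilon)f_j\pi_j=\rho+dv\wedge\Big(\hat\omega-\sum k_j(v/\varepsilon)f_j\pi_j\Big)+O(\varepsilon).
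\]
The terms of the last sum have disjoint supports, and each $\pi_j$ is $O(\varepsilon)$-close to a form which is elementary for the new $J$. Fix $\varepsilon$ small. Then $\phi$ is positive outside a compact set $Z\subset\operatorname{int}W$, and near $Z$ there is a single smooth elementary form $\pi$ with $\phi+dv\wedge\pi$ positive. So $\phi+f\,dv\wedge\pi$ is positive on $W$, for a cutoff $f\geq0$ equal to $1$ near $Z$.

\emph{Second layering.} For small $l$, write $f=\sum f_\alpha$, where $f_\alpha\geq0$ is supported in a ball of radius $l$ about a point $p_\alpha$, and $|df_\alpha|\leq C/l$. Take the $p_\alpha$ to be $l/2$-separated. Colour them with colours $j(\alpha)\in\{1,\ldots,m\}$, with $m$ independent of $l$, so that points of one colour are a large fixed multiple of $l$ apart. In a chart from a fixed finite product atlas, let $\pi_\alpha$ be the constant extension of $\pi(p_\alpha)$. Put $\varepsilon=l^{3/2}$ and
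\[
\begin{split}
\phi'&=\phi+d\sum\varepsilon K_{j(\alpha)}(v/\varepsilon)f_\alpha\pi_\alpha\\
&=\phi+f\,dv\wedge\pi-\sum k_{j(\alpha)}(v/\varepsilon)f_\alpha\,dv\wedge\pi_\alpha+O(l^{1/2}).
\end{split}
\]
This is uniformly positive outside the supports of the functions $k_{j(\alpha)}(v/\varepsilon)f_\alpha$.

Near $p_\alpha$ take linear coordinates $(x,y)$ of bounded distortion with $y_1=v$ and $\pi_\alpha=dy_2\wedge dy_3$. Enclose each layer of the support in a product $D\times Y$, of thickness comparable to $\varepsilon$ in $y_1$ and of size $O(l)$ otherwise. We may assume these products remain disjoint when enlarged by a small fixed factor. On an enlarged product,
\[
\phi'=\phi(p_\alpha)+dF\wedge\pi_\alpha+d\nu,\qquad F=\sum_{\alpha'}\varepsilon K_{j(\alpha')}(v/\varepsilon)f_{\alpha'} .
\]
Here $\nu$ is the radial primitive of $\phi-\phi(p_\alpha)$, plus $\sum\varepsilon K_{j(\alpha')}f_{\alpha'}(\pi_{\alpha'}-\pi_\alpha)$. Thus $|\nu|=O(l^2)$ and $|d\nu|=O(l)$.

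Subtract $d(\zeta\nu)$, where $\zeta$ is $1$ on $D\times Y$ and is supported in the enlargement. The change is $O(l^2/\varepsilon)=O(l^{1/2})$, so positivity outside the supports persists. On $D\times Y$ the new form is $\phi(p_\alpha)+dF\wedge dy_2\wedge dy_3$. The plane $\{dy=0\}$ is complex at $p_\alpha$, so $\phi(p_\alpha)$ vanishes on it. By Lemma \ref{collapse}(i), applied to $\phi(p_\alpha)+dv\wedge\pi_\alpha$, the product is a hole.
\end{proof}

\section{Global construction}

We now prove Theorem \ref{ball}. Embed $P$ in the interior of $B^7$, with the right orientation and fixing $0$, and apply Proposition \ref{holes} to the region between $\partial P$ and $\partial B^7$. We get a closed form $\phi$ on $B^7\setminus0$ which equals $\phi_\delta$ on $P$. By Proposition \ref{tip}(a), the holes do not depend on $\delta$.

Let $w\to0$ with $1/w\in\Z$. The \textbf{collapsing scales} and the two \textbf{fluxes} will be
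\begin{equation}\label{scales}
\delta=w^2\ \ll\ \varrho=w^{5/4}\ \ll\ w,\qquad\qquad s=w^{13/4}\ \ll\ b=Aw^3 ,
\end{equation}
where $A$ is a large constant. These satisfy the hypotheses of Proposition \ref{tip}(c). All constants and compact sets of forms below are independent of $w$. We describe the construction for one hole. It is carried out for all holes simultaneously, using disjoint strips.

\subsection{Concentrating the deficit}

Choose coordinates so that $[0,1]^3\subset\operatorname{int}Y$, and the set where $\phi$ is not positive lies in $Z\times Z'$. Here $Z\subset\operatorname{int}D$ is a closed ball and $Z'\subset(0,1)^3$ is compact.

Choose a straight segment in $\operatorname{int}D\setminus Z$, with transverse linear coordinates $p\in\R^3$. Call the cylinder $\{|p|\leq2\vartheta\}$ over it the \textbf{neck}, where $\vartheta$ is a small constant fixed below. Choose a solid torus $V\cong B^3\times S^1$ in $\operatorname{int}D$, which contains $Z$ in its interior and meets the neck in $\{|p|\leq\vartheta\}$. Take cutoffs $f(x),g(y)\geq0$, equal to $1$ near $Z$ and $Z'$ respectively, with $f$ supported in $\operatorname{int}V$ away from the neck, and $g$ supported in $(0,1)^3$. By Lemma \ref{collapse}, $\phi+\lambda_1fg\,\vol$ is positive on the hole for some constant $\lambda_1$.

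Order the points $y^1=0,y^2,\ldots,y^n$ of $[0,1]^3\cap w\Z^3$ along a self-avoiding lattice path. Split $g$ by a partition of unity at scale $w$, and apply the Poincar\'e lemma with compact support to each piece. This gives
\[
g\,\vol=\sum_j g_j\,\vol+d\Gamma ,
\]
where $g_j=O(1)$ is supported in $\{|y-y^j|<w/10\}$, and $\Gamma=O(w)$ is a compactly supported 2-form on $\operatorname{int}Y$. Replace $\phi$ by
\[
\phi+\lambda_1d(f\Gamma)=\phi+\lambda_1fg\,\vol-\lambda_1f\sum g_j\,\vol+O(w).
\]
The product $D\times Y$ is still a hole, with $\Psi$ bounded. Now $\phi$ is uniformly positive on it outside the thin sets $\supp f\times\{|y-y^j|\leq w/10\}$.

\subsection{A long coassociative strip}

Let $X_0=S^3\times(-1,2)$, with its flat triple. Its part $t>1$ sits in $P$ as a coassociative submanifold $\{z=0\}$. Join a point with $t=2$, $z=0$ to $D\times\{0\}$ by an arc. The arc runs inside $\{z=0\}$ until it leaves $P$, ends inside $D\times\{0\}$, and otherwise avoids the holes.

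The coassociative planes containing a given vector form a connected space. So we may thicken the arc to a 4-dimensional strip which is coassociative at the points of the arc, and lies in $\{z=0\}$ and $D\times\{0\}$ at its ends. The restriction of $\phi$ to the strip has a radial primitive, which vanishes to second order on the arc and is zero near the ends. Extend this primitive, cut it off close to the arc, and subtract its derivative. After this $C^0$-small change, which is independent of $w$, a thinner strip is exactly coassociative.

Continue the strip inside $D$. Let it enter $V$ just after the neck and before $\supp f$, widen to fill $V$, and then wind around $V$ forever. We parametrize it by $(p,\tau)\in B^3\times[0,\infty)$, with period $1$ for large $\tau$, so that it is embedded until it first leaves the neck.

Now lift the strip to height $y=c(\tau)$. Here $c=y^j$ on the $j$-th turn, and $c$ moves along the edge from $y^j$ to $y^{j+1}$ in the neck, with a fixed profile. Stop just before the $n$-th passage through the neck. Over any point of $D$, different heights are at least $w/\sqrt2$ apart. Hence, with $z=y-c(\tau)$ and $r=|z|$, the tube $\{r<w/3\}$ is embedded. It contains every point of the hole where $\phi$ is not positive.

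In the neck the lift is not coassociative, because
\[
-d(y\cdot\omega)=-d(z\cdot\omega)-\sum c_i'\,d\tau\wedge\omega_i .
\]
Write $\omega_i=d\alpha_i$ with $|\alpha_i|\leq C|p|$. For each passage, add $d(\zeta\sum c_i'\,\alpha_i\wedge d\tau)$ to $\phi$. The cutoff $\zeta$ is $1$ on $\{|p|\leq\vartheta,\ r\leq w/4\}$ and is supported in $\{|p|<2\vartheta,\ r<w/3\}$. This cancels the extra term for $r\leq w/4$. Since $|c'|=O(w)$, the change is at most $C\vartheta+O(w)$, with $C$ independent of $\vartheta$. We fix $\vartheta$ small enough to preserve positivity.

Extend $z$ to fixed tubular coordinates along the part of the strip between $P$ and the hole. We have arrived at the following situation on $\{r\leq w/4\}$. The triple $\omega^3$ induced by $\phi$ at $z=0$, without its $O(w)$ error terms, is independent of $w$ and eventually periodic in $\tau$. We can write
\begin{equation}\label{E}
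\phi=\vol-d(z\cdot\omega^3)+E,\qquad
E^{3,0},E^{2,1}=O(1),\quad E^{1,2}=O(w),\quad E^{0,3}=O(r).
\end{equation}
Over $X_0$ we read (\ref{E}) with $E=0$ on all of $X_0\times\{r\leq w/4\}$. This agrees with $\phi_\delta$ where $r>\delta$ or $t>1$. The radial primitive in $z$ gives $E=d\nu$, with $\nu^{2,0},\nu^{1,1}=O(r)$ and $\nu^{0,2}=O(wr)$.

\subsection{Iterated collapse along the strip}\label{main}

Let $\X=X_0\cup(\operatorname{int}B^3\times[0,3))$, a fixed open 4-manifold. We identify it with the union of $X_0$ and the long strip by a stretching $\tau\mapsto S(\tau)$. We take $S$ to be the identity for $\tau\leq1$ and a translation for $\tau\geq2$, with $1\leq S'\leq Cw^{-3}$. The points over $\supp f$ then lie in a fixed compact ball in the strip.

Choose a fixed isotopy $\psi_T$ of $\X$, for $0\leq T\leq1$, with compact support disjoint from $\{t\leq-\frac34\}$. We require that $\psi_1=\mathrm{id}$, and that $\psi=\psi_0$ carries $\{\chi_0=1\}$ over this ball, for every hole. Put $\chi=\chi_0\circ\psi^{-1}$.

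\medskip
\noindent\textbf{A path of triples.} The positive triples inducing a given orientation form a space homotopy equivalent to $SO(3)$. Since $\pi_1(SO(3))=\Z_2$, on the infinite strip there is a homotopy $\omega^T$, $2\leq T\leq3$, which is stationary near $X_0$ and is 2-periodic for large $\tau$. It joins $\omega^3$ to a triple $\omega^2$ which is standard in the coordinates $(\tau,p)$ for $\tau\geq1$. Define positive triples on $\X$ by
\[
\Omega^T=\begin{cases}
(\psi_T)_*\omega^2,&0\leq T\leq1,\\
\omega^2\text{ with }d\tau\text{ replaced by }(S')^{T-1}d\tau,&1\leq T\leq2,\\
S^*\omega^T,&2\leq T\leq3,
\end{cases}
\]
reparametrized monotonically so as to be smooth in $T$. At parameter $T$ we measure forms on $\X$ in a fixed metric with $d\tau$ stretched in the same way: not at all for $T\leq1$, and fully for $T\geq2$. Then $\Omega^T$ is uniformly positive, $d\Omega^T$ is bounded, and any fixed cutoff on $\X$ has bounded derivative. Also $\partial_T\Omega^T$ is $O(1)$ outside $[1,2]$, and $O(|\log w|)$ inside.

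\medskip
\noindent\textbf{Cutoffs.} Choose fixed compactly supported cutoffs $\zeta_0,\zeta_1,\chi_1$ on $\X$, each equal to $1$ near the support of the one before, with $\zeta_0=1$ near the support of the isotopy. We take $\chi_1$ to extend the earlier function $\chi_1(t)$ from $\{t\leq\frac32\}$. Choose functions of $r$ as follows.
\begin{itemize}
\item $T_0$ increases from $0$ for $r\leq2\delta$ to $3$ for $r\geq\varrho$, with $rT_0'\leq C/|\log w|$.
\item $\beta=1$ for $r\leq\varrho$, $\beta=0$ for $r\geq2\varrho$, and $|\beta'|\leq C/\varrho$.
\item $F$ decreases from $1$ for $r\leq\varrho$ to $0$ near $w/4$, with $|F'|\leq C/w$, and $-F'\geq cr^2/w^3$ on $[2\varrho,w/5]$.
\item $H=r^3/\delta^3$ for $r\leq2\delta$, $rH'\geq1$ on $[\delta,2\varrho]$, $H'\geq0$ for $r\leq w/5$, and $H=0$ near $w/4$. Moreover $|H|+|rH'|\leq C|\log w|$.
\end{itemize}
Put
\[
T=3-\zeta_0(3-T_0),\qquad K=s\chi_1^2H-b\chi F,
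\]
and let $\sigma$ be the pullback of the area form by $z/r$. Define
\begin{equation}\label{new}
\tilde\phi=\phi_1+d(K\sigma),\qquad
\phi_1=\phi-d(\zeta_1\beta\nu)-d\big(z\cdot(\Omega^{T}-\Omega^3)\big).
\end{equation}
We use this formula on $\X\times\{r<w/4\}$, minus the set $\psi(\{t\leq1\})\times\{r\leq\delta\}$. It is smooth there, since $\chi$ is supported in $\psi(\{t<1\})$ and $r^3\sigma$ is smooth. It is closed, and it agrees with $\phi$ near $r=w/4$ and outside a compact subset of $\X$.

\begin{lem}
If $A$ is large, then $\tilde\phi$ is positive for all small $w$.
\end{lem}

\begin{proof}
\emph{The form $\phi_1$.} We claim that $\phi_1^{0,3}=O(r|\log w|)$, and that $\phi_1-\phi_1^{0,3}$ lies in a compact set of fibred forms. Cutting off $E$ leaves $(1-\zeta_1\beta)E-d(\zeta_1\beta)\wedge\nu$, which obeys the same bounds as $E$ in (\ref{E}). It remains to treat $-d(z\cdot\Omega^T)$. Its $(0,3)$ part is $O(r|\log w|)$. With $n=z/r$, its $(1,2)$ part is given by the triple
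\[
\Omega_i^T+n_i\,(r\partial_rT)\;n\cdot\partial_T\Omega^T .
\]
For $T\notin[1,2]$ the second term tends to zero. For $T\in[1,2]$ it vanishes unless $\tau\geq1$. In that case, after a rotation, the triple reads in an orthonormal coframe
\[
(1+h)e^{01}+e^{23},\qquad e^{02}+e^{31},\qquad e^{03}+e^{12} .
\]
Here $0\leq h\leq C$, because $0\leq r\partial_rT\leq C/|\log w|$ and $0\leq\log S'\leq C|\log w|$. This proves the claim.

\emph{The error terms.} We have $d(K\sigma)=\lambda\vol+d_xK\wedge\sigma$, where $\lambda=r^{-2}\partial_rK$ and $|\sigma|=r^{-2}$. For $r\leq w/5$ both terms of $K$ contribute nonnegatively to $\lambda$. For $r\geq w/5$ we have $\lambda\geq-Cs|\log w|/w^3\to0$. We count any negative part of $\lambda$ as an error of type $(3,0)$, and so assume $\lambda\geq0$. Since $r^2\lambda\leq Cw^{5/4}|\log w|$,
\[
(1+\lambda)\,|\phi_1^{0,3}|^2\to0 .
\]
Next we check that $r^{-4}|d_xK|^2=o(1+\lambda)$, uniformly.
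\begin{itemize}
\item For $r\geq2\varrho$, the left side is at most $Cb^2/\varrho^4=O(w)$.
\item For $r\leq2\varrho$, the term $s\chi_1^2H$ contributes at most $Cs^2\chi_1^2H^2/r^4$, while $\lambda\geq s\chi_1^2H'/r^2$. The ratio is $O(s|\log w|^2/\delta)\to0$.
\item For $r\leq2\varrho$, the term $b\chi F$ occurs only where $\chi_1=1$ and $r>\delta$. It contributes at most $Cb^2/r^4$, while $\lambda\geq s/r^3$. The ratio is $O(b^2/s\delta)=O(w^{3/4})$.
\end{itemize}

\emph{Conclusion.} We apply Lemma \ref{collapse}(ii), whose compact sets do not depend on $A$. There are three cases.
\begin{itemize}
\item If $\chi_1=1$ and $r\leq2\varrho$, then $\lambda\geq s/(2\varrho)^3\to\infty$.
\item If $\chi=1$ and $2\varrho\leq r\leq w/5$, then $\lambda\geq cA$. We choose $A$ with $cA\geq\lambda_0$.
\item At all other points $\phi_1=\phi$, and we are outside the thin sets over $\supp f$. So $\phi_1-\phi_1^{0,3}$ lies in a compact set of positive forms, and $\lambda\geq0$ suffices. \qedhere
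\end{itemize}
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{ball}]
Consider the region $r<2\delta$. Over the support of the isotopy, the term $E$ has been removed and $\Omega^T=\psi_*\omega^2$. Over the rest of $X_0$, we have $E=0$ and all the $\Omega^T$ equal the flat triple. Also $\chi\circ\psi=\chi_0$ and $\chi_1\circ\psi=\chi_1$. Therefore $(\psi\times\mathrm{id})^*\tilde\phi$ coincides with (\ref{core}) over $\{t<\frac32\}$, wherever $r>\delta$ or $t>1$.

So the core of Proposition \ref{tip}(c), attached by $\psi\times\mathrm{id}$, fills the set omitted from (\ref{new}). Near $t=-1$ the map $\psi$ is the identity and the core agrees with $\phi_\delta$. We obtain a closed $G_2$-structure whose only singularity is the tip of $\phi_C$.

The new manifold arises from $B^7$ by cutting along $\X\times\{r=\frac32\delta\}$ and regluing by $\psi\times\mathrm{id}$. This map is isotopic to the identity with compact support. Hence the new manifold is diffeomorphic to $B^7$, by a map which is the identity near $0$ and near $\partial B^7$.
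\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
A spin 7-manifold carries a positive 3-form. Gromov's theorem for closed forms (\cite{Gromov}, \cite[section 10.2]{EM}) states that on a connected open manifold, a form satisfying an open diffeomorphism invariant pointwise condition is homotopic to a closed such form, in any prescribed cohomology class. Apply it to $M\setminus o$, and then apply Theorem \ref{ball} to a ball around $o$.

Near $o$ the form is $d(R^3\omega)$ in polar coordinates. Pull it back by a radial diffeomorphism which is $R\mapsto e^{-1/R}$ for small $R$. It then extends smoothly by zero across $o$. Its class is the prescribed one, since $H^3(M)$ injects into the cohomology of the complement of a ball.
\end{proof}

Following Donaldson \cite[section 4]{DonaldsonBoundary}, consider closed definite forms on the oriented sphere $S^6$. Write $\rho_0\prec\rho_1$ if, up to orientation preserving diffeomorphisms, they are the boundary values of a smooth closed $G_2$-structure on $S^6\times[0,1]$ inducing the product orientation.

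\begin{cor}\label{directed}
Let $\rho_C$ be the restriction of $\phi_C$ to its link. For every closed definite form $\rho$ on $S^6$, we have $c\rho_C\prec\rho$ for all small $c>0$. In particular, any finite set of closed definite forms has a common lower bound.
\end{cor}

\begin{proof}
Choose $\omega$ taming $J_\rho$. Apply Theorem \ref{ball} to the germ of $\rho+d(v\omega)$ along $v=0$, and remove a small conical neighbourhood of the singular point.
\end{proof}

\subsection{Open questions}

\begin{itemize}
\item Does the link of $\phi_C$ bound a smooth closed $G_2$-structure on a ball, on the side of the vertex? By Theorem \ref{ball} and the gluing in \cite[Proposition 2]{DonaldsonBoundary}, this is equivalent to the solvability of every boundary value problem on $B^7$.

\item Is $c\rho_C\prec\rho_C$ for $c=1$? This would give a closed $G_2$-structure on a mapping torus of $S^6$, for which $b_3=0$. Our proof needs the vertex to be much smaller than the holes, and gives no information on this.
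\end{itemize}

\end{document}
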